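\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}[thm]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\capa}{cap}
\numberwithin{equation}{section}

\title{Optimal Discrepancy in Discrete Load Balancing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study load balancing with indivisible tokens: each of $n$ nodes holds an integer load, and in every round matched nodes share their tokens equally, with a coin toss for an odd token. For the standard ways of choosing the matchings, the discrepancy (largest load minus smallest load) is known to drop to $3$ within the spectral time bound for divisible load. Discrepancy $1$ cannot be reached this quickly in general.

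We close this gap, and we do so for every sequence of matchings. Thirteen consecutive time intervals, each of which would balance divisible load, bring the discrepancy to $2$ with high probability. For random matchings we bound the delay caused by rounding by an additive term, which is $O(\log^2 n)$ on graphs of bounded degree. For randomized diffusion on a $d$-regular graph we find the sharp order of the discrepancy, $\min\{d,\sqrt{d\log n}\}$. The proofs adapt the fragmentation process and the random walks with shared clocks that Elboim, Peres and Peretz used for the asynchronous DeGroot dynamics.
\end{abstract}

\maketitle

\section{Introduction}

Repeated local averaging is the basic method for balancing load in a network. If load can be divided arbitrarily, the dynamics is linear, and its speed is that of a Markov chain. If load consists of indivisible tokens, every average has to be rounded. How much is lost by rounding? This question goes back at least to \cite{MGS,RSW}, and successive papers \cite{FS,SS,BEF} have shown that randomized rounding loses little.

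The best results we know of leave three problems open. First, in the standard matching models the discrepancy reaches $3$ within the spectral time bound \cite{BEF} and need not reach $1$ \cite{MS10}, so the optimal value is undecided. Second, for a general sequence of matchings the known discrepancy bounds grow with $n$, unless one waits much longer than for divisible load. Third, for the randomized diffusion of \cite{BCF}, the known bounds on general graphs grow with $n$ even when the degree is fixed. We settle all three.

Our starting point is the work of Elboim, Peres and Peretz \cite{EPP} on the asynchronous DeGroot dynamics. They condition on the update times and write an opinion as a weighted average of independent inputs. They then measure how spread out the weights are through collisions of random walks that share those update times. We treat the rounding errors as the inputs, and we apply the method along the whole trajectory of a token. The chance that a token stays high above the average turns out to be exponentially small in the expected number of walks that collide with it. This number admits a lower bound valid for every trajectory.

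\subsection{Model and results}
Let $V$ be a set of $n$ vertices. A \emph{schedule} is a sequence $\cP_1,\cP_2,\ldots$ of partitions of $V$ into blocks. It is a \emph{matching schedule} if every block has one or two vertices. Vertex $v$ starts with an integer load $X_0(v)$. In round $t$, each block of $\cP_t$ is balanced as follows. If the block has $b$ vertices and total load $qb+\rho$, with $0\le\rho<b$, then $\rho$ uniformly chosen vertices of the block get load $q+1$ and the others get load $q$. Fresh randomness is used in each block and each round. We call the resulting load vector $X_t$. A random schedule is always assumed independent of the rounding and of $X_0$.

Let $A_t$ be the matrix that replaces a vector by its average on each block of $\cP_t$, and let $A_{s,t}:=A_t\cdots A_{s+1}$. The \emph{continuous process} is $\xi_t:=A_{0,t}X_0$. Write
\[
\disc(f):=\max_v f(v)-\min_v f(v),\qquad \mu:=\frac1n\sum_v X_0(v),
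\]
and let $K\ge1$ be an upper bound on $\disc(X_0)$. The largest load never increases and the smallest never decreases. Logarithms are natural unless a base is shown.

As in \cite{SS}, we measure time by the progress of the continuous process. An interval $(s,t]$ is \emph{$K$-smoothing} if $\disc(A_{s,t}f)\le 1/n$ for every $f\in\RR^V$ with $\disc(f)\le K$. Our first theorem assumes nothing else about the schedule.

\begin{thm}\label{thm:main}
Fix an integer $k\ge1$ and $\delta>0$. Consider a matching schedule in which $(0,t]$ is the union of a $K$-smoothing interval and $k$ subsequent disjoint $1$-smoothing intervals. Then
\begin{equation}\label{eq:main}
\PP\Big(\max_v|X_t(v)-\mu|\ge1+\delta\Big)\le n^{1-k\delta^2/\log 16+o(1)},
\end{equation}
where $o(1)\to0$ as $n\to\infty$, uniformly in the schedule, $K$ and $X_0$. In particular, with probability $1-n^{-\Omega(1)}$,
\begin{itemize}
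\item[{\rm (i)}] the discrepancy is at most $5$ after two $K$-smoothing intervals,
\item[{\rm (ii)}] the discrepancy is at most $2$ after thirteen $K$-smoothing intervals.
\end{itemize}
\end{thm}

The value $2$ is optimal: for every matching schedule, reaching discrepancy $1$ takes $\Omega(n)$ rounds from some initial loads (Claim~\ref{claim:one}). The obstruction occurs only when $\mu$ is nearly an integer. If $\mu$ is at distance at least $\delta$ from the integers, then \eqref{eq:main} gives discrepancy $1$ after $O(\delta^{-2})$ intervals. One interval does not suffice for bounded discrepancy \cite{MS10}. We do not claim that the numbers $5$ and thirteen are optimal.

For example, consider a \emph{balancing circuit}, that is, a matching schedule of period $d$. If $\lambda<1$ is the second largest singular value of $A_{0,d}$, then $O(\log(Kn)/(1-\lambda))$ periods form a $K$-smoothing interval. Hence the same order of periods gives discrepancy $2$.

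For random matchings, the constant factor in Theorem~\ref{thm:main} can be replaced by an additive term.

\begin{assumption}[random matchings]\label{ass:random}
The schedule consists of random matchings in a connected graph $G=(V,E)$. Given the earlier matchings, each edge belongs to the next one with probability at least $p>0$. We write $g$ for the smallest positive eigenvalue of the Laplacian $L$ of $G$ (the degree matrix minus the adjacency matrix).
\end{assumption}

In the usual random matching model, $1/p$ is of the order of the maximal degree. In the asynchronous model, one uniform edge is used in each round and $p=1/|E|$.

\begin{thm}\label{thm:random}
There is a universal constant $C$ such that the following holds under Assumption~\ref{ass:random} for all large $n$. Let $\tau:=\min\{t:\max_v|\xi_t(v)-\mu|\le1/4\}$, and let
\[
T\ge \frac{C\log n}{p}\,\min\Big\{\log n,\frac1g\Big\}
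\]
be an integer. Then $\disc(X_{\tau+T})\le2$ with probability at least $1-n^{-2}$. In particular, the discrepancy is at most $2$ after $O(\log(Kn)/(pg))$ rounds, with probability at least $1-2n^{-2}$.
\end{thm}

Here $\tau$ is the balancing time of the given initial loads, which may be far below the worst case. On a cycle with $p$ of order one, the spectral bound is of order $n^2\log(Kn)$, while rounding adds only $O(\log^2n)$ rounds to $\tau$.

We next consider \emph{randomized diffusion} on a connected graph $G$. Fix an integer $D$ larger than the maximal degree. In each round, every vertex splits its load into $D$ integer parts that are as equal as possible, and puts them in uniformly random order. It sends one part to each neighbor and keeps the remaining parts. For $d$-regular graphs and $D=d+1$ this is the algorithm of \cite{BCF}. Let $\lambda<1$ be the norm of $I-L/D$ on vectors of sum zero.

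\begin{thm}\label{thm:diffusion}
There is a universal constant $C$ such that, for all large $n$ and each $t\ge C\log(KnD)/(1-\lambda)$, the discrepancy of randomized diffusion after $t$ rounds is at most
\[
\min\big\{2D,\ 4\sqrt{D\log n}\big\}
\]
with probability at least $1-3n^{-2}$.
\end{thm}

Claim~\ref{claim:diffusion} shows that this discrepancy has the right order on every graph.

The last theorem is a counterpart, for tokens, of the fast consensus from independent initial opinions found in \cite{EPP,EPP2}.

\begin{thm}\label{thm:iid}
Suppose that Assumption~\ref{ass:random} holds and that the initial loads are i.i.d.\ with values in $\{0,1,\ldots,K\}$. There is a universal constant $C$ such that, if $n$ is large depending on $K$ and $t\ge CK^4p^{-1}\log^2n$, then $\disc(X_t)\le2$ with probability at least $1-n^{-2}$.
\end{thm}

The order $p^{-1}\log^2n$ is attained on the cycle (Claim~\ref{claim:cycle}).

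\subsection{Related work}
Rabani, Sinclair and Wanka \cite{RSW} bounded $X_t-\xi_t$ by expanding it as a linear combination of rounding errors. Friedrich and Sauerwald \cite{FS} obtained much smaller bounds with randomized rounding. For general matching schedules, Sauerwald and Sun \cite{SS} proved discrepancy $O(\log^\eps n)$ within a constant multiple of the continuous smoothing time, and $O(\log\log n)$ within $O(\log\log n)$ times that time. They also obtained a large constant discrepancy for random matchings on regular graphs and for circuits of bounded period. Berenbrink, Els\"asser, Friedetzky, Hosseinpour, Kaaser, Kling and Sauerwald \cite{BEF} reached discrepancy $3$ within the spectral bound on arbitrary graphs, for circuits, random matchings and the asynchronous model. Theirs is the closest earlier result.

Discrepancy $2$ was known for the asynchronous model on the complete graph \cite{BFKK} and for a cascade of a constant number of block networks \cite{MS09}. A block network is a particular smoothing interval of length $\log_2n$. Mavronicolas and Sauerwald \cite{MS10} showed that one such network gives discrepancy $\log_2\log_2n+\Theta(1)$ in the worst case, and that two give at most $17$. Theorem~\ref{thm:main}(i) lowers $17$ to $5$ and allows arbitrary smoothing intervals.

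For randomized diffusion on $d$-regular graphs, the earlier general bounds include $O(d\log\log n/(1-\lambda))$ in \cite{BCF} and $O(d^2\sqrt{\log n})$ in \cite{SS}. Other algorithms achieve $O(\sqrt{d\log n})$ \cite{Shiraga}, or achieve $O(d)$ by tracking the continuous flows \cite{ABS} or by running for longer \cite{BKK}. Random initial loads were studied by Cai and Sauerwald \cite{CS}, and the version of Theorem~\ref{thm:iid} for divisible load and Poisson clocks is in \cite{EPP2}.

We borrow several tools besides the method of \cite{EPP}. The description of tokens as random walks, and the telescoping bound in Lemma~\ref{lem:linear}, come from \cite{SS} in the case of matchings. Moving tokens so that their heights never increase is an idea used in \cite{BEF}. The capacity defined below is the quantity that governs survival among moving traps \cite{DGRS}. Testing a field against an equilibrium measure is familiar from entropic repulsion \cite{BDZ}. What we add is the bound on the loads along a token's own trajectory (Lemma~\ref{lem:marker}) and the lower bounds on capacity.

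\section{Fragmentation Process and Capacity}\label{sec:frag}

This section defines the capacity of a path and states three propositions about it. They are proved in Section~\ref{sec:walks}. We use the Euclidean norm and inner product on $\RR^V$, and $\one_u$ is the indicator of $u$. Each $A_t$ is an orthogonal projection with nonnegative entries, and it preserves sums.

Fix a schedule. The \emph{fragmentation process} started from $u$ at time $s$ is $A_{s,t}\one_u$, $t\ge s$. It is the law at time $t$ of the \emph{walk} that starts from $u$ at time $s$ and moves in each round to a uniform vertex of its current block. All such walks follow the same schedule, which takes the place of the shared clocks of \cite{EPP}.

A \emph{path} on $[s,t]$ is a sequence $\gamma=(\gamma_s,\ldots,\gamma_t)$ in which $\gamma_{r-1}$ and $\gamma_r$ lie in the same block of $\cP_r$ for all $s<r\le t$.

\begin{definition}
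Start a walk $Y^v$ from every vertex $v$ at time $s$. The \emph{capacity} of a path $\gamma$ on $[s,t]$ is the expected number of these walks that meet it:
\[
\capa(\gamma):=\sum_{v\in V}\PP\big(Y^v_r=\gamma_r\text{ for some }r\in[s,t]\big).
\]
If the schedule or the path is random, they are held fixed in this formula, so that the capacity is a random variable.
\end{definition}

The first proposition reduces the control of rounding to a lower bound on capacity.

\begin{prop}\label{prop:reduction}
Fix a schedule, initial loads, times $s\le t$, a number $\delta>0$ and an integer $J\ge1$. Let $\Gamma^u$ be the path on $[s,t]$ of a walk started from $u$. Then
\[
\min_u\xi_s(u)-1-\delta<X_t(v)<\max_u\xi_s(u)+1+\delta\qquad\text{for all }v\in V,
\]
except on an event of probability at most
\[
2J\sum_{u\in V}\EE\Big[e^{-\delta^2\capa(\Gamma^u)/2}\Big]+2ne^{-J^2}.
\]
\end{prop}

The second shows that if the fragmentation process spreads out, then every path has large capacity.

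\begin{prop}\label{prop:det}
Let $s=t_0<t_1<\cdots<t_k=t$, and let $\gamma$ be any path on $[s,t]$.
\begin{itemize}
\item[{\rm (a)}] In a matching schedule, if all entries of all the matrices $A_{t_{i-1},t_i}$ are at most $\eps$, then
\[
\capa(\gamma)\ge k\log_4\frac{1}{\eps\capa(\gamma)}.
\]
\item[{\rm (b)}] In any schedule, if $\|A_{t_{i-1},t_i}f\|\le\|f\|/2$ for all $i$ and all $f$ of sum zero, then $\capa(\gamma)\ge\min\{k/4,n/2\}$.
\end{itemize}
\end{prop}

The third treats random matchings, where capacity grows long before the walk is mixed.

\begin{prop}\label{prop:random}
Under Assumption~\ref{ass:random}, let $s$ be a finite stopping time of the schedule and let $1\le\kappa\le n/2$. Let $T\ge 96\kappa p^{-1}\min\{\kappa,1/g\}$ be an integer, and let $\Gamma$ be the path on $[s,s+T]$ of a walk started from a fixed vertex. Then, averaging over both the schedule and the walk,
\[
\PP\big(\capa(\Gamma)\le\kappa\big)\le e^{-\kappa}.
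\]
\end{prop}

\section{Random Walks with a Shared Schedule}\label{sec:walks}

\subsection{Proof of Proposition~\ref{prop:reduction}}

Here is the plan. We realize the dynamics so that tokens never move up in their stacks. A token that is high at time $t$ has then seen a large load at every point of its trajectory. Given the trajectory, we form a weighted average of these loads, with weights determined by the probability that another walk meets the trajectory. Conditioning on the trajectory biases the rounding, but the bias raises this weighted average by at most one. The remaining fluctuation is subgaussian, with variance parameter the reciprocal of the capacity.

We start with the rounding in one block.

\begin{lem}\label{lem:block}
Let $x$ be a uniformly random rearrangement of a fixed vector whose entries differ by at most $1$. If $a$ has sum zero, then $\EE e^{\langle a,x\rangle}\le e^{\|a\|^2/4}$.
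\end{lem}

\begin{proof}
Obtain $a'$ from $a$ by replacing $a_i$ and $a_j$ by their average. Then
\[
\langle a,x\rangle=\langle a',x\rangle+\tfrac12(a_i-a_j)(x_i-x_j),\qquad \|a\|^2-\|a'\|^2=\tfrac12(a_i-a_j)^2 .
\]
Exchanging $x_i$ and $x_j$ preserves both the law of $x$ and the value of $\langle a',x\rangle$. Since $\cosh y\le e^{y^2/2}$,
\[
\EE e^{\langle a,x\rangle}
=\EE\Big[e^{\langle a',x\rangle}\cosh\frac{(a_i-a_j)(x_i-x_j)}2\Big]
\le e^{(\|a\|^2-\|a'\|^2)/4}\,\EE e^{\langle a',x\rangle}.
\]
Repeat this step, always averaging a largest and a smallest entry. The decrements of the squared norm are summable, so the vectors tend to zero, and the bound telescopes.
\end{proof}

Let $N_r:=X_r-A_rX_{r-1}$ be the rounding error in round $r$, and let $\mathcal F_r$ be the history up to that round. Given $\mathcal F_{r-1}$, the restrictions of $N_r$ to the blocks are independent, and each has sum zero. Applying Lemma~\ref{lem:block} to $a-A_ra$ on each block gives, for every $a\in\RR^V$,
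\begin{equation}\label{eq:round}
\EE\big[e^{\langle a,N_r\rangle}\mid\mathcal F_{r-1}\big]\le\exp\Big(\frac{\|a\|^2-\|A_ra\|^2}4\Big).
\end{equation}

\begin{lem}\label{lem:linear}
For every nonzero $a\in\RR^V$ and $y\ge0$, we have $\PP(\langle a,X_t-\xi_t\rangle\ge y)\le e^{-y^2/\|a\|^2}$.
\end{lem}

\begin{proof}
Put $a_t:=a$ and $a_{r-1}:=A_ra_r$. Then $\langle a,X_t-\xi_t\rangle=\sum_{r=1}^t\langle a_r,N_r\rangle$. By \eqref{eq:round} and telescoping, the moment generating function of this sum at $\theta$ is at most $e^{\theta^2\|a\|^2/4}$. Use Markov's inequality with $\theta=2y/\|a\|^2$.
\end{proof}

Next we introduce the tokens. Adding an integer to all loads, we may assume that they are nonnegative. Keep the tokens at $v$ in a stack, at heights $1,\ldots,X_r(v)$. A block of size $b$ and total load $qb+\rho$ is balanced in two stages.
\begin{enumerate}
\item By a fixed rule, give $\rho$ of its stacks the target size $q+1$ and the others the target size $q$. Move the surplus tokens from the tops of the stacks that exceed their targets to the tops of those that fall short.
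\item Assign the $b$ stacks, including the empty ones, to the $b$ vertices by a uniformly random bijection.
\end{enumerate}
This realizes the dynamics. A token moved in the first stage leaves a height of at least $q+1$ and arrives at a height of at most $q+1$. Hence \emph{the height of a token never increases}.

A \emph{marker} is placed at a fixed vertex at time $s$. In each later round, between the two stages, it is attached to one of the stacks in its block, and it then travels with that stack. The choice of stack in round $r$ may be any function of $\mathcal F_{r-1}$. For instance, a marker can follow a given token. Denote its path on $[s,t]$ by $\Gamma$.

Given $\mathcal F_{r-1}$, the position $\Gamma_r$ is uniform in the block of $\Gamma_{r-1}$. Thus $\Gamma$ has the law of the walk. Moreover, if the marker has followed a fixed path $\gamma$ so far, its chance of following the rest of $\gamma$ does not depend on anything else in the history. Conditioning on $\{\Gamma=\gamma\}$ therefore has only the following effect. In each round $r\in(s,t]$, the marked stack is sent to $\gamma_r$, and the other stacks of that block are assigned uniformly to its other vertices. All other bijections remain uniform and independent of the past.

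Fix a path $\gamma$ on $[s,t]$. For $0\le r\le t$, let $a_r(v)$ be the probability that a walk started from $v$ at time $r$ meets $\gamma$ at some time in $[\max\{r,s\},t]$. Then $0\le a_r\le1$, and $a_r(\gamma_r)=1$ for $r\ge s$. With the convention $A_{t+1}a_{t+1}=0$, the Markov property gives
\begin{equation}\label{eq:back}
a_r=\begin{cases}
A_{r+1}a_{r+1}+w_r\one_{\gamma_r},& s\le r\le t,\\
A_{r+1}a_{r+1},& 0\le r<s,
\end{cases}
\end{equation}
where $w_r:=1-(A_{r+1}a_{r+1})(\gamma_r)\in[0,1]$. Summing over the vertices, we get
\begin{equation}\label{eq:mass}
\sum_{r=s}^t w_r=\sum_va_s(v)=\capa(\gamma).
\end{equation}
Raising one coordinate from $1-w_r$ to $1$ adds at most $2w_r$ to the squared norm. Hence
\begin{equation}\label{eq:energy}
\sum_{r=1}^t\big(\|a_r\|^2-\|A_ra_r\|^2\big)\le2\capa(\gamma).
\end{equation}

\begin{lem}\label{lem:marker}
For every marker, every path $\gamma$ on $[s,t]$ with the same starting vertex, and every $\theta\ge0$,
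\[
\EE\Big[\exp\Big(\theta\sum_{r=s}^tw_rX_r(\gamma_r)\Big)\,\Big|\,\Gamma=\gamma\Big]
\le\exp\Big(\theta\langle a_s,\xi_s\rangle+\Big(\theta+\frac{\theta^2}2\Big)\capa(\gamma)\Big).
\]
\end{lem}

\begin{proof}
We have $\langle a_r,X_r\rangle=\langle a_r,N_r\rangle+\langle A_ra_r,X_{r-1}\rangle$. Sum over $1\le r\le t$, and use \eqref{eq:back} and $\langle a_0,X_0\rangle=\langle a_s,\xi_s\rangle$. This gives
\begin{equation}\label{eq:duality}
\sum_{r=s}^tw_rX_r(\gamma_r)=\langle a_s,\xi_s\rangle+\sum_{r=1}^t\langle a_r,N_r\rangle .
\end{equation}
Write $\EE_\gamma$ for expectation given $\Gamma=\gamma$. For $r\le s$, the bound \eqref{eq:round} holds under $\EE_\gamma$ unchanged. We claim that for $s<r\le t$,
\begin{equation}\label{eq:biased}
\EE_\gamma\big[e^{\theta\langle a_r,N_r\rangle}\mid\mathcal F_{r-1}\big]
\le\exp\Big(\theta w_{r-1}+\frac{\theta^2}4\big(\|a_r\|^2-\|A_ra_r\|^2\big)\Big).
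\end{equation}

Only the block $B$ that contains $\gamma_{r-1}$ and $\gamma_r$ needs a new argument. If $b:=|B|=1$, it has no rounding error. Otherwise, let $\alpha\in[0,1]$ be the mean of $a_r$ on $B':=B\setminus\{\gamma_r\}$. Since $a_r(\gamma_r)=1$ and $N_r$ has sum zero on $B$,
\begin{equation}\label{eq:split}
\sum_{v\in B}a_r(v)N_r(v)=(1-\alpha)N_r(\gamma_r)+\sum_{v\in B'}\big(a_r(v)-\alpha\big)N_r(v).
\end{equation}
Rounding up a multiple of $1/b$ adds at most $1-1/b$. The first term on the right is therefore at most
\[
(1-\alpha)\Big(1-\frac1b\Big)=1-\frac{1+(b-1)\alpha}{b}=1-(A_ra_r)(\gamma_{r-1})=w_{r-1}.
\]
The stacks on $B'$ are in uniformly random order, so Lemma~\ref{lem:block} applies to the second term of \eqref{eq:split}. As the mean minimizes the sum of squared deviations,
\[
\sum_{v\in B'}\big(a_r(v)-\alpha\big)^2\le\sum_{v\in B}\big(a_r(v)-(A_ra_r)(v)\big)^2 .
\]
Multiplying over the blocks proves \eqref{eq:biased}. Now take successive conditional expectations in \eqref{eq:duality}, and use \eqref{eq:mass} and \eqref{eq:energy}.
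\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
Let $M:=\max_u\xi_s(u)$ and $H:=\lceil M+1+\delta\rceil$. By \eqref{eq:mass}, $\langle a_s,\xi_s\rangle\le M\capa(\gamma)$. If $X_r(\gamma_r)\ge H$ for all $r\in[s,t]$, then $\sum_rw_rX_r(\gamma_r)\ge(M+1+\delta)\capa(\gamma)$. Apply Lemma~\ref{lem:marker} with $\theta=\delta$ and Markov's inequality, and then average over $\gamma$. For every marker started from $u$, we obtain
\begin{equation}\label{eq:survive}
\PP\big(X_r(\Gamma_r)\ge H\text{ for all }r\in[s,t]\big)\le\EE\Big[e^{-\delta^2\capa(\Gamma^u)/2}\Big].
\end{equation}

For each $u\in V$ and each integer $j\in[H,H+J)$, take a marker that follows the token located at $u$ at height $j$ at time $s$. If there is no such token, the marker chooses its stacks by any fixed rule. By Lemma~\ref{lem:linear},
\[
\PP\big(\max_uX_s(u)\ge H+J\big)\le ne^{-J^2}.
\]
Suppose that this event fails and that $\max_vX_t(v)\ge H$. Some token then has height at least $H$ at time $t$, and hence throughout $[s,t]$. It is followed by one of our $nJ$ markers, and the event in \eqref{eq:survive} occurs for that marker. A union bound gives half of the stated error probability for the upper inequality.

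The process $-X_t$ obeys the same dynamics, started from $-X_0$. This gives the lower inequality.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:det}}

We now compute the capacity forward in time. Given a path $\gamma$ on $[s,t]$, set $h_s:=\one_{\gamma_s}$, and for $r>s$ set
\begin{equation}\label{eq:forward}
h_r:=A_rh_{r-1}+z_r\one_{\gamma_r},\qquad z_r:=1-(A_rh_{r-1})(\gamma_r).
\end{equation}
This is a fragmentation process whose mass at $\gamma_r$ is refilled to $1$ after every round. In particular, $0\le h_r\le1$ and $0\le z_r\le1$. Its total mass is
\[
c_r:=\sum_vh_r(v)=1+z_{s+1}+\cdots+z_r .
\]

\begin{claim}\label{claim:forward}
We have $c_t=\capa(\gamma)$.
\end{claim}

\begin{proof}
Let $R_r$ be the diagonal matrix that sets the coordinate $\gamma_r$ to zero, and let $\one$ be the vector of ones. By \eqref{eq:back} and \eqref{eq:forward},
\[
\one-a_s=R_sA_{s+1}R_{s+1}\cdots A_tR_t\one,\qquad
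\one-h_t=R_tA_t\cdots R_{s+1}A_{s+1}R_s\one .
\]
The two matrix products are transposes of each other, so the two vectors have the same sum.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:det}]
\noindent{\bf (a)} Blocks have at most two vertices and $h_{r-1}(\gamma_{r-1})=1$, so $z_r\le1/2$. The refill in round $r$ multiplies one coordinate by $(1-z_r)^{-1}$. By convexity of $-\log(1-z)$ on $[0,1/2]$, this factor is at most $4^{z_r}$. Thus $h_r\le4^{z_r}A_rh_{r-1}$ coordinatewise. Iterating over $(t_{i-1},t_i]$ and evaluating at $\gamma_{t_i}$, we find
\[
1=h_{t_i}(\gamma_{t_i})
\le4^{c_{t_i}-c_{t_{i-1}}}\big(A_{t_{i-1},t_i}h_{t_{i-1}}\big)(\gamma_{t_i})
\le4^{c_{t_i}-c_{t_{i-1}}}\,\eps c_t .
\]
The product of these $k$ inequalities gives $1\le4^{c_t}(\eps c_t)^k$, which is (a).

\medskip

\noindent{\bf (b)} We may assume that $c_t\le n/2$. Let $y_i$ be the norm of $h_{t_i}$ minus its mean. Then $y_0\le1$, and $y_i\ge1-c_t/n\ge1/2$ because $h_{t_i}(\gamma_{t_i})=1$. By \eqref{eq:forward},
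\[
h_{t_i}=A_{t_{i-1},t_i}h_{t_{i-1}}+\sum_{t_{i-1}<r\le t_i}z_rA_{r,t_i}\one_{\gamma_r},
\]
whence $y_i\le y_{i-1}/2+c_{t_i}-c_{t_{i-1}}$. Summing over $i$ gives
\[
\frac k4\le\frac12\sum_{i=1}^ky_i\le\frac{y_0}2+c_t-1\le c_t. \qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:random}}

Condition on $s$ and on the schedule up to time $s$, and put $t:=s+T$. Run \eqref{eq:forward} along $\Gamma$. Then $h_r$ is determined by $\mathcal G_r$, the history of the schedule and the walk up to time $r$. Let
\[
Q_r:=\|h_{r-1}\|^2-\|A_rh_{r-1}\|^2=\frac12\sum_{\{u,v\}\in\cP_r}\big(h_{r-1}(u)-h_{r-1}(v)\big)^2 .
\]
The refill in round $r$ adds at most $2z_r$ to the squared norm, so
\begin{equation}\label{eq:dissipation}
\sum_{r=s+1}^tQ_r\le2c_t .
\end{equation}
We show that $Q_r$ cannot be too small on average while the total mass is small.

Suppose that $c_{r-1}\le\kappa$, and define
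\[
U:=\frac12\sum_{\{u,v\}\in E}\big(h_{r-1}(u)-h_{r-1}(v)\big)^2,\qquad
W:=\Big\|h_{r-1}-\frac{c_{r-1}}n\one\Big\|^2 .
\]
Then $0\le Q_r\le\min\{U,W\}$, and Assumption~\ref{ass:random} gives
\[
\EE[Q_r\mid\mathcal G_{r-1}]\ge pU\ge\tfrac12pgW .
\]
Since $h_{r-1}(\Gamma_{r-1})=1$ and $c_{r-1}\le n/2$, we have $W\ge1/4$. Fewer than $2\kappa\le n$ vertices have $h_{r-1}>1/2$. So $G$ contains a simple path with at most $2\kappa$ edges from $\Gamma_{r-1}$ to a vertex where $h_{r-1}\le1/2$. The Cauchy--Schwarz inequality along this path gives $U\ge1/(16\kappa)$.

By concavity, $1-e^{-x}\ge(x/y)(1-e^{-y})$ for $0\le x\le y$. Using this with $x=Q_r$, once for $y=U$ and once for $y=W$, we get
\[
\EE\big[1-e^{-Q_r}\mid\mathcal G_{r-1}\big]
\ge\max\Big\{p\big(1-e^{-1/(16\kappa)}\big),\ \frac{pg}2\big(1-e^{-1/4}\big)\Big\}
\ge\beta,
\]
where $\beta:=\frac p{32}\max\{1/\kappa,g\}$. This holds on the event $\{c_{r-1}\le\kappa\}$. As $c_r$ is nondecreasing, \eqref{eq:dissipation} implies
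\[
e^{-2\kappa}\,\PP(c_t\le\kappa)\le\EE\Big[\prod_{r=s+1}^te^{-Q_r}\one_{\{c_{r-1}\le\kappa\}}\Big]\le(1-\beta)^T\le e^{-3\kappa}.
\]
Claim~\ref{claim:forward} completes the proof. \qed

\section{Arbitrary Initial Loads}

In this section we apply Proposition~\ref{prop:reduction} with $J=\lceil\log n\rceil$, so that $ne^{-J^2}$ is smaller than every fixed power of $1/n$ for large $n$. We also use the fact that integers in an open interval of integer length $\ell$ differ by at most $\ell-1$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $s$ be the end of the first interval. Then $|\xi_s(v)-\mu|\le1/n$ for all $v$. Each later interval maps $\one_u$ to a vector of mean $1/n$ and discrepancy at most $1/n$. Hence Proposition~\ref{prop:det}(a) applies with $\eps=2/n$. Every path $\gamma$ on $[s,t]$ therefore satisfies either $\capa(\gamma)\ge k\log_4n$ or
\[
\capa(\gamma)\ge k\log_4\frac{n}{2k\log_4n}=(k-o(1))\log_4n .
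\]
Proposition~\ref{prop:reduction}, with $\delta-1/n$ in place of $\delta$, now gives \eqref{eq:main}.

Note that $\log16<3$. For (i), take $k=1$ and $\delta=2$, so that the loads lie in $(\mu-3,\mu+3)$. For (ii), take $k=12$ and $\delta=1/2$, so that they lie in $(\mu-\frac32,\mu+\frac32)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Under Assumption~\ref{ass:random}, each round multiplies $\EE\|\xi_t-\mu\one\|^2$ by at most $1-pg/2$. By Markov's inequality,
\begin{equation}\label{eq:tau}
\PP(\tau>t)\le16nK^2e^{-pgt/2}.
\end{equation}
In particular, $\tau$ is a finite stopping time of the schedule.

Condition on the whole schedule, and apply Proposition~\ref{prop:reduction} on $[\tau,\tau+T]$ with $\delta=1/4$. Its conclusion puts all loads in $(\mu-\frac32,\mu+\frac32)$. To average the error probability over the schedule, use Proposition~\ref{prop:random} with $\kappa=128\log n$. If $C$ is large enough, this gives
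\[
\EE\big[e^{-\capa(\Gamma^u)/32}\big]\le e^{-\kappa/32}+e^{-\kappa}\le2n^{-4}.
\]
The error probability is thus at most $4Jn^{-3}+2ne^{-J^2}\le n^{-2}$ for large $n$. The last assertion of the theorem follows from \eqref{eq:tau}, since the discrepancy never increases.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diffusion}]
We express diffusion by a schedule on the set $V\times\{1,\ldots,D\}$ of $N:=nD$ \emph{slots}. Each vertex reserves one of its slots for each neighbor. Let $\pi$ be the involution that, for every edge $\{u,v\}$, exchanges the slot of $u$ reserved for $v$ with the slot of $v$ reserved for $u$. It fixes the other slots. Let $\cP$ be the partition of the slots by vertex, and let $A$ be its averaging matrix. Spread each initial load as evenly as possible over the slots of its vertex.

One round of diffusion balances the blocks of $\cP$ and then permutes the slot loads by $\pi$. Relabel the slots by $\pi^t$ after round $t$. The slot loads then follow our dynamics with the schedule $\cP,\pi\cP,\cP,\pi\cP,\ldots$, and the load of a vertex at time $t$ is the sum over a deterministic set of $D$ slots.

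On vectors that are constant on the blocks of $\cP$, the matrix $A\pi$ acts as $I-L/D$. Up to permutation matrices on either side, $A_{r,r+\ell}$ equals $(A\pi)^{\ell-1}A$. Hence
\begin{equation}\label{eq:slots}
\|A_{r,r+\ell}f\|\le\lambda^{\ell-1}\|f\|\qquad\text{for all $f$ of sum zero.}
\end{equation}
It follows that, from some time $s=O(\log(KN)/(1-\lambda))$ on, the continuous process is within $1/(4D)$ of $\mu/D$ at every slot.

By \eqref{eq:slots}, intervals of length $1+\lceil1/(1-\lambda)\rceil$ satisfy the hypothesis of Proposition~\ref{prop:det}(b). If $C$ is large enough, $(s,t]$ can be divided into $\lceil512\log N\rceil$ intervals of at least this length. For large $n$, every path on $[s,t]$ then has capacity at least $128\log N$. Apply Proposition~\ref{prop:reduction} to the $N$ slots, with $\delta=1/4$ and $J=\lceil\log N\rceil$. With probability at least $1-N^{-2}$, the slot loads at time $t$ differ by at most $2$, and so the vertex loads differ by at most $2D$.

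Finally, apply Lemma~\ref{lem:linear} with $a$ equal to plus or minus the indicator of the $D$ slots of a vertex. With probability at least $1-2n^{-2}$, every vertex load is within $\frac14+\sqrt{3D\log n}$ of $\mu$. The discrepancy is then at most $4\sqrt{D\log n}$.
\end{proof}

\section{IID Initial Loads}

Independent initial loads enter Lemma~\ref{lem:marker} as one more source of noise. There is then no need to wait for the continuous process.

\begin{proof}[Proof of Theorem~\ref{thm:iid}]
Let $m:=\EE X_0(v)$. Condition on the schedule and take $s=0$. The law of a marker's path does not depend on $X_0$, so the initial loads remain i.i.d.\ given $\Gamma=\gamma$. We have $\|a_0\|^2\le\sum_va_0(v)=\capa(\gamma)$. By Hoeffding's lemma,
\[
\EE e^{\theta\langle a_0,X_0\rangle}\le\exp\Big(\Big(\theta m+\frac{\theta^2K^2}8\Big)\capa(\gamma)\Big).
\]
Combine this with Lemma~\ref{lem:marker}, and use Markov's inequality with $\theta=2/(4+K^2)$. For every marker, we get
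\[
\PP\Big(X_r(\gamma_r)\ge m+\tfrac32\text{ for all }r\in[0,t]\,\Big|\,\Gamma=\gamma\Big)\le\exp\Big(-\frac{\capa(\gamma)}{2(4+K^2)}\Big).
\]
Now average over the path and the schedule. By Proposition~\ref{prop:random} with $\kappa=8(4+K^2)\log n$, the result is at most $2n^{-4}$, provided that $C$ and $n$ are large enough.

As in the proof of Proposition~\ref{prop:reduction}, take one marker for each vertex and each initial height in $\{1,\ldots,K\}$. Heights never increase, so
\[
\PP\big(\max_vX_t(v)\ge m+\tfrac32\big)\le2Kn^{-3}.
\]
The same argument applies to $K-X_t$. Thus all loads lie in $(m-\frac32,m+\frac32)$ with probability at least $1-4Kn^{-3}\ge1-n^{-2}$.
\end{proof}

\section{Tightness of the Results}

The rounding errors have conditional mean zero, so $\EE X_t=\xi_t$ for a fixed schedule and fixed initial loads. By convexity, $\EE\disc(X_t)\ge\disc(\xi_t)$. In this sense tokens cannot be balanced faster than divisible load. We give three further lower bounds.

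\subsection{Discrepancy one requires linear time}
The following observation is due to Mavronicolas and Sauerwald \cite{MS10}. We include its short proof.

\begin{claim}\label{claim:one}
For every matching schedule, deterministic or random, and every $t$, there are initial loads of discrepancy $2$ such that $\PP(\disc(X_t)\le1)\le t/(n-1)$.
\end{claim}

\begin{proof}
Let $X_0$ be a uniformly random arrangement of $(0,2,1,\ldots,1)$. The discrepancy remains $2$ until the loads $0$ and $2$ are matched. Up to that time, the dynamics can be realized by exchanging the loads of each matched pair with probability $1/2$. Such exchanges preserve the uniform arrangement. Under that law, the loads $0$ and $2$ are matched in a given round with probability at most $1/(n-1)$. Take a union bound over the rounds, and choose an arrangement for which the probability is at most its average.
\end{proof}

When $n$ is a power of two, matching along the $\log_2n$ directions of the hypercube in turn gives a $K$-smoothing interval for every $K$. So for this schedule, discrepancy $1$ may require $\Omega(n/\log n)$ smoothing intervals.

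\subsection{A lower bound for diffusion}

\begin{claim}\label{claim:diffusion}
There is a universal constant $c>0$ with the following property. Run randomized diffusion on any graph, from i.i.d.\ $\mathrm{Bin}(D,1/2)$ loads. For every $t$, the discrepancy after $t$ rounds is at least $c\min\{D,\sqrt{D\log n}\}$ with probability $1-o(1)$ as $n\to\infty$.
\end{claim}

\begin{proof}
Splitting a $\mathrm{Bin}(D,1/2)$ load into $D$ parts in random order produces $D$ independent fair bits. Each vertex then collects $D$ of the $nD$ bits. Hence the loads are i.i.d.\ $\mathrm{Bin}(D,1/2)$ at every time.

By Stirling's formula, there are constants $c_1,C_1>0$ such that
\[
\PP\big(\mathrm{Bin}(D,1/2)\ge D/2+y\big)\ge c_1e^{-C_1y^2/D}\qquad\text{for }0\le y\le D/4 .
\]
For $y=\min\{D/4,\sqrt{D\log n/(2C_1)}\}$, the right side is at least $c_1n^{-1/2}$. With probability $1-o(1)$, some load is therefore at least $D/2+y$ and, by symmetry, some load is at most $D/2-y$.
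\end{proof}

\subsection{A lower bound with i.i.d.\ initial loads}
As in \cite{EPP}, the slow example is a cycle, where long arcs of atypical initial values occur.

\begin{claim}\label{claim:cycle}
Consider the asynchronous model on the $n$-cycle, so that $p=1/n$, with i.i.d.\ initial loads uniform on $\{0,1,2,3\}$. There is $c>0$ such that $\PP(\disc(X_t)=3)\ge1/2$ for all large $n$ and all $t\le cp^{-1}\log^2n$.
\end{claim}

\begin{proof}
Let $\ell:=\lfloor\frac14\log_4n\rfloor$. A given arc of $2\ell+1$ vertices has constant load $3$ with probability at least $n^{-1/2}/4$, and the same holds for load $0$. Considering disjoint arcs, we see that with probability $1-o(1)$ arcs of both kinds exist. Condition on such initial loads, and let $u$ and $v$ be the centers of an arc of threes and an arc of zeros.

Averaging over the schedule and the rounding gives $\EE X_t=(I-L/(2n))^tX_0$. The walk with transition matrix $I-L/(2n)$ has centered steps of variance $1/n$. By Chebyshev's inequality, its displacement at time $t$ exceeds $\ell$ with probability at most $t/(n\ell^2)$. For $t\le n\ell^2/30$, it follows that
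\[
\PP\big(X_t(u)\ne3\big)\le\EE\big[3-X_t(u)\big]\le\tfrac1{10},\qquad
\PP\big(X_t(v)\ne0\big)\le\EE X_t(v)\le\tfrac1{10}.
\]
Hence $\disc(X_t)=3$ with probability at least $4/5-o(1)$.
\end{proof}

\end{document}
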